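# Non-archimedean SYZ fibrations for general toric degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Gross–Siebert toric degeneration of Calabi–Yau varieties in characteristic zero whose special fibre has normal components. We prove that its dual intersection complex $B$ is the essential skeleton of the generic fibre $X$. We construct a retraction $X^{\rm an}\to B$ that induces the Gross–Siebert affine structure and is an affinoid torus fibration outside the smallest possible discriminant. Such a fibration was previously known for Batyrev–Borisov complete intersections with a unimodular ambient fan, outside a larger discriminant.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$, and let $R=k[[t]]$ and $K=k((t))$. We write $\operatorname{val}_x$ for the valuation at a point $x$ of a $K$-analytic space, with $\operatorname{val}_x t=1$. A continuous map is an *affinoid torus fibration* if, locally on the target, it is isomorphic to the restriction of $\operatorname{trop}:(\mathbb G_m^d)^{\rm an}\to\mathbb R^d$ over an open set. Such a map gives its target an integral affine structure [KS].

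### Known results

Nicaise, Xu and Yu [NXY] constructed a non-archimedean SYZ fibration from a good minimal dlt model with reduced special fibre. Its discriminant lies in the codimension two cells of the dual complex. Gross and Siebert [GS06] attach a different singular affine structure to a toric degeneration. The components of such a degeneration are usually not $\mathbb Q$-Cartier, so the model has no Berkovich retraction.

The Gross–Siebert structure has been realized by a non-archimedean fibration in the following cases:

- quartic surfaces, by Kontsevich and Soibelman [KS, §4.2.5];
- quintic threefolds, by Mazzon and Pille-Schneider [MPS];
- hypersurfaces $z_0\cdots z_{d+1}+tF=0$ in $\mathbb P^{d+1}$ with $F$ general, by Pille-Schneider [PS];
- Gross's degenerations [Gro] of Batyrev–Borisov complete intersections **with unimodular ambient fan**, by Yamamoto [Y24, Theorem 1.1].

To my knowledge the last result is the strongest so far. It identifies the essential skeleton with the dual intersection complex. It also shows that $\delta\circ\operatorname{trop}$ is an affinoid torus fibration outside the set $\Gamma$ defined below, where $\delta$ is the tropical contraction of [Y21].

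### New results

In this paper a *toric degeneration* $\mathcal X\to\operatorname{Spec}R$ is one in the sense of [GS06, Definition 4.1], with the standing assumptions that $\mathcal X$ is a scheme and, as in [Gro, §1], that the components of the special fibre $X_0$ are normal. The generic fibre $X$ has dimension $d$ and may be singular. The dual intersection complex $B$ is a $d$-manifold glued from lattice polytopes, called cells.

Choose any point $a_\tau$ in the relative interior of each cell $\tau$. The simplices $[a_{\tau_0},\dots,a_{\tau_l}]$, for flags $\tau_0<\dots<\tau_l$, triangulate $B$. The Gross–Siebert affine structure is defined on $B\setminus\Gamma$, where $\Gamma$ is the union of the simplices with $\dim\tau_0\ge1$ and $\dim\tau_l\le d-1$.

Let $e=[v,w]$ be an edge of a $(d-1)$-cell $\kappa$, and let $\sigma,\sigma'$ be the maximal cells containing $\kappa$. Call $(e,\kappa)$ *singular* if the loop through $v,\sigma,w,\sigma'$ has nontrivial linear monodromy. The *minimal discriminant* $\Gamma_{\min}\subset\Gamma$ is the union of the simplices with $e\le\tau_0$ and $\tau_l\le\kappa$ for some singular pair $(e,\kappa)$.

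**Theorem A.** *For every toric degeneration there are a canonical embedding $\iota:B\to X^{\rm an}$ and a continuous map $\rho:X^{\rm an}\to B$ with $\rho\circ\iota=\mathrm{id}$ and the following properties.*

1. *If $K_X$ is torsion, then $\iota$ is a piecewise integral affine isomorphism onto the essential skeleton $\operatorname{Sk}(X)$.*
2. *The map $\rho$ is an affinoid torus fibration over $B\setminus\Gamma_{\min}$, and it induces the Gross–Siebert affine structure on $B\setminus\Gamma$.*

Here $\operatorname{Sk}(X)$ is the closure of the set of divisorial points minimizing the weight of a nowhere vanishing pluricanonical form [MN]. We use this definition for singular $X$ too.

The set $\Gamma_{\min}$ is optimal. Every neighbourhood of one of its points contains a loop with nontrivial monodromy, so the affine structure extends across none of its points.

Theorem A requires no toric embedding, genericity, unimodularity or simplicity. It applies, for example, to the projective toric degenerations obtained from the reconstruction theorem of [GS11]. It also strengthens Yamamoto's theorem for his own map.

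**Theorem B.** *Let $\mathcal X$ be Gross's toric degeneration of Batyrev–Borisov complete intersections attached to any good subdivision, not necessarily unimodular or simplicial, with $X$ irreducible. Then $\operatorname{trop}:\operatorname{Sk}(X)\to B$ is a piecewise integral affine isomorphism. The map $\delta\circ\operatorname{trop}$ has the same fibres as $\rho$ over $B\setminus\Gamma_{\min}$. In particular it is an affinoid torus fibration there and induces the Gross–Siebert structure.*

Both improvements occur in familiar examples. The toric variety $\mathbb P^4/\mu_5$, with weights $(0,1,2,3,4)$, has terminal quotient singularities and so has no crepant unimodular subdivision. Its anticanonical hypersurfaces, the free quotients of quintics, are covered by Theorem B but not by [Y24]. For the mirror quartic, $B$ is the unimodularly triangulated boundary of a tetrahedron of side $4$. There $\Gamma$ has $96$ points and $\Gamma_{\min}$ has $24$.

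### Method

Comparing a formal neighbourhood with a toric one is an idea of [NXY, MPS], and using one chart for each vertex follows [MPS, PS, Y24]. Those papers obtain the vertex charts from explicit small resolutions. Here no equations are available at the points where $\mathcal X$ is not toroidal.

Instead we use the minimal model program to lift monomials from a component of $X_0$ with prescribed vanishing on the other components (§3). The lifts give a torus fibration over the star of each vertex, without the nefness hypothesis of [MPS] (§4). They also give an inequality that forces these fibrations to glue (§5). A topological extension argument then produces $\rho$ (§6). Only this last step, which concerns the fibres over $\Gamma_{\min}$, depends on choices other than the $a_\tau$.

## 2. Notation

We recall what we need from [GS06, §4] and [Gro, §1]. The scheme $\mathcal X$ is integral, normal, Gorenstein, proper and flat over $R$. The fibre $X_0$ is reduced. Its components $X_v$, indexed by the vertices of $B$, are complete toric varieties. They are glued along toric strata, and each meets the union of the others in its whole toric boundary.

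A cell $\tau$ corresponds to a torus orbit $O_\tau$ of dimension $d-\dim\tau$, with closure $X_\tau=\bigcup_{\tau'\ge\tau}O_{\tau'}$.

Let $Z\subset X_0$ be the closed set where the family is not toroidal, that is, not étale locally smooth over a toric model. By the definition of a toric degeneration, **$Z$ contains no orbit**. It misses the open orbits, so it has codimension at least $2$ in $X_0$. For an edge $e$ put
$$Z_e=\overline{Z\cap O_e}.$$

The letter $\sigma$ denotes a maximal cell. The open sets $V_\sigma=\bigcup_{\tau\le\sigma}O_\tau$ cover $X_0$. Let $\Lambda_\sigma$ be the group of integral affine functions on $\sigma$, and let $P_\sigma$ be the monoid of nonnegative ones. Write $\chi^\ell$ for the monomials of $k[P_\sigma]$, with $t=\chi^1$, and put
$$\mathcal Y_\sigma=\operatorname{Spec}\big(k[P_\sigma]\otimes_{k[t]}R\big),\qquad D_\ell=\sum_{w\le\sigma}\ell(w)X_w\quad(\ell\in\Lambda_\sigma).$$
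The generic fibre of $\mathcal Y_\sigma$ is a torus. Its special fibre has closed strata $Y_\tau$ for $\tau\le\sigma$.

The construction of $B$ gives the following facts. They hold in the Zariski topology because the components of $X_0$ are normal.

**(F1)** There is an étale $R$-morphism $\alpha$ from a neighbourhood of the point $O_\sigma$ to $\mathcal Y_\sigma$ that pulls each $Y_\tau$ back to $X_\tau$.

**(F2)** At each point of $V_\sigma\setminus Z$, all $D_\ell$ are Cartier. The ideal of $X_\tau$, for $\tau\le\sigma$, is generated there by local equations of the $D_\ell$ with $\ell\in P_\sigma$ and $\ell|_\tau\ne0$.

**(F3)** Let $v\le\sigma$ and $\ell(v)=0$. On $(X_v\cap V_\sigma)\setminus Z$, the divisor $D_\ell$ restricts to the divisor of a unique character $z^{m(\ell)}$. The map $\ell\mapsto m(\ell)$ is an isomorphism onto the character lattice $M_v$ of $X_v$, and it identifies $X_v\cap V_\sigma$ with $Y_v$.

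Put $\operatorname{St}(v)=\bigcup_{\tau\ge v}\operatorname{int}\tau$. The formula $\langle m(\ell),\psi_v(b)\rangle=\ell(b)$ defines an open embedding
$$\psi_v:\operatorname{St}(v)\to\operatorname{Hom}(M_v,\mathbb R),$$
which sends each cell into the corresponding cone of the fan of $X_v$. Let $W_v$ be the open star of $v$ in the triangulation, so that $\overline W_v\subset\operatorname{St}(v)$. The Gross–Siebert atlas consists of the maps $\psi_v|_{W_v}$ and the interiors of the maximal cells.

The *flag of* $b\in B$ is the flag $\tau_0<\dots<\tau_l$ whose simplex contains $b$ in its relative interior. Then $b\in\operatorname{int}\tau_l$, and $b\in\overline W_v$ if and only if $v\le\tau_0$.

Finally, $c:X^{\rm an}\to X_0$ denotes the centre map. Preimages of Zariski open sets under $c$ are closed.

## 3. Lifting monomials

We use the following theorems about varieties over $k$.

**(M1)** Let $(V,\Theta+H)$ be a pair with $\Theta$ reduced and $H$ effective, having no common component. It is log canonical (lc) near $\Theta$ if and only if the normalization of $\Theta$, with the different, is lc [Kaw].

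**(M2)** If $V$ is affine and klt and $D$ is a Weil divisor, there is a small projective birational morphism $V'\to V$ such that $V'$ is $\mathbb Q$-factorial and the strict transform of $-D$ is relatively nef. This follows from [BCHM, Corollaries 1.4.2 and 1.4.3]: take a small $\mathbb Q$-factorialization, and run a relative MMP with boundary a small multiple of an effective divisor linearly equivalent to $-D$.

**(M3)** Let $(V',\Xi)$ be klt and let $L$ be a $\mathbb Q$-Cartier Weil divisor. Then $\mathcal O(L)$ is Cohen–Macaulay [KM, Corollary 5.25]. If $\mu:V'\to V$ is projective and birational and $L-K_{V'}-\Xi$ is $\mu$-nef, then $R^1\mu_*\mathcal O(L)=0$ [KMM, Theorem 1-2-5 and Remark 1-2-6].

**(M4)** The reduced part of the boundary of a plt pair is normal [KM, Proposition 5.51].

**Proposition 3.1.**

(a) *Let $v\le\sigma$ and $y\in X_v\cap V_\sigma$. Suppose that $\ell\in\Lambda_\sigma$ vanishes at $v$ and is positive at all other vertices of $\sigma$. Then there is $g\in\mathcal O_{\mathcal X}(-D_\ell)_y$ with $g|_{X_v}=z^{m(\ell)}$.*

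(b) *Let $E$ be a prime divisor over $\mathcal X$ with centre in $X_0$. Its log discrepancy $a(E)$ with respect to $(\mathcal X,X_0)$ is nonnegative, and is positive if the centre lies in $Z$.*

*Proof.* It suffices to work near a closed point $y\in V_\sigma$. Take an affine neighbourhood $\operatorname{Spec}A$ of $y$ with trivial relative dualizing sheaf and with special fibre $U_0\subset V_\sigma$. The domain of $\alpha$ contains the generic points of all orbits in $V_\sigma$. By prime avoidance there is $h\in A$, nonzero at the generic point of every orbit meeting $U_0$, such that $\alpha$ is defined on $\{h\ne0\}$. In particular $h$ vanishes on $Z\cap U_0$.

*Step 1: reduction to varieties.* By Néron–Popescu desingularization [St, Tag 07GC], $R$ is a filtered colimit of smooth $k[t]$-algebras $S$. Put $S_0=\operatorname{Spec}S/tS$. For large $S$, the algebra $A$ descends to a flat finitely presented $S$-algebra $A_S$, and $h$ and the étale morphism $\alpha|_{\{h\ne0\}}$ descend too.

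Since $\varinjlim S/tS=k$, we may enlarge $S$ so that
$$\Theta:=\operatorname{Spec}A_S/tA_S\cong U_0\times S_0,$$
with $h$ and $\alpha$ modulo $t$ obtained by base change from $U_0$. After localizing $S$, we may assume that $S$ and $S_0$ are integral. Write $\Theta_w=(X_w\cap U_0)\times S_0$. Let $V$ be a sufficiently small affine neighbourhood of the image of $y$ in $\operatorname{Spec}A_S$.

*Step 2: singularities of $V$.* The scheme $V$ is Gorenstein along its Gorenstein Cartier divisor $\Theta$. Where $h\ne0$, it is smooth over the toric variety $\operatorname{Spec}k[P_\sigma]$. It is also smooth at the smooth points of $\Theta$. The remaining points of $\Theta$ have codimension at least $2$ in $\Theta$, so no divisorial component of the singular locus of $V$ meets $\Theta$. We may therefore assume that $V$ is a normal variety with $K_V\sim0$.

Let $H=\operatorname{div}h$. The different of $(V,\Theta)$ on $\Theta_w$ is the toric boundary times $S_0$, because it is computed at codimension one points, where the pair is toroidal. The divisor $H$ contains no stratum. Hence adding $\varepsilon H$ to this different gives an lc pair for small rational $\varepsilon>0$. By (M1), after shrinking $V$,
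$$(V,\Theta+\varepsilon H)\ \text{ is lc}.\tag{3.1}$$
Thus $(V,\Theta)$ is lc, and none of its lc centres lies in $H$. Since $V\setminus H$ is klt, $V$ is klt.

*Step 3: proof of (a).* Put $D=\sum_w\ell(w)\Theta_w$ and choose $\mu:V'\to V$ as in (M2). Primes denote strict transforms. Since $\mu$ is small, $V'$ is klt, $(V',\Theta')$ is lc, and $K_{V'}\sim\Theta'\sim0$.

For small rational $\eta>0$, the divisor $\Xi=\Theta'-\Theta'_v-\eta D'$ has coefficients in $[0,1)$, so $(V',\Xi)$ is klt. For $L=-D'-\Theta_v'$ we have
$$L-K_{V'}-\Xi\sim_{\mathbb Q}-(1-\eta)D'.$$
By (M3), $H^1(V',\mathcal O(L))=0$. So every global section of the ideal sheaf
$$\mathcal Q=\mathcal O(-D')/\mathcal O(L)\subset\mathcal O_{\Theta'_v}$$
lifts to $H^0(V',\mathcal O(-D'))=H^0(V,\mathcal O(-D))$.

We claim that $\mu^*z^{m(\ell)}$ is a section of $\mathcal Q$. It suffices to check this at each associated point $\xi$ of $\mathcal O_{\Theta'_v}/\mathcal Q$. Both $\mathcal O(-D')$ and $\mathcal O(L)$ are Cohen–Macaulay. Hence $\mathcal Q$ has depth at least $2$ at points of codimension at least $2$ in $\Theta'_v$, and $\mathcal O_{\Theta'_v}/\mathcal Q$ has positive depth there. So $\xi$ has codimension one in $\Theta'_v$. It also lies in $\operatorname{Supp}D'$.

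Thus $\xi$ is a codimension two point of $V'$ lying on two components of $\Theta'$. By (M4) the pair $(V',\Theta')$ is not plt at $\xi$, so $\xi$ is the generic point of an lc centre. Then $\mu(\xi)$ is the generic point of an lc centre of $(V,\Theta)$, and therefore $\mu(\xi)\notin H$. Near $\mu(\xi)$, the function $\alpha^*\chi^\ell$ is a section of $\mathcal O(-D)$ whose restriction to $\Theta_v$ is a unit times $z^{m(\ell)}$. This proves the claim.

We obtain $g_S\in H^0(V,\mathcal O(-D))$ restricting to $z^{m(\ell)}$. Let $g$ be its pullback to $\mathcal X$ near $y$. Then $g|_{X_v}=z^{m(\ell)}$. Moreover $g/\alpha^*\chi^\ell$ is regular where $h\neq0$, so $g$ vanishes to order at least $\ell(w)$ along each $X_w$ through $y$. This proves (a).

*Step 4: proof of (b).* Choose $y$ in the closure of the centre of $E$. Take a regular affine $R$-scheme $\mathcal W$ of finite type, birational over $\operatorname{Spec}A$, on which $E$ appears. After shrinking $\mathcal W$ we may assume the following.

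- The reduced special fibre is $E=\{s=0\}$, and it is smooth.
- The map to $\operatorname{Spec}A$ is an open immersion after inverting $t$.
- The functions $t$ and $h$ are units times $s^N$ and $s^j$.
- A generator of $\omega_{A/R}$ pulls back to $s^i$ times a generator of $\omega_{\mathcal W/R}$.

Then $a(E)=1+i-N$. These data descend to large $S$, with $\mathcal W_S$ flat and Gorenstein over $S$ and $E_S=E\times S_0$. Here we use that relative dualizing sheaves commute with base change.

The scheme $\mathcal W_S$ is smooth over $k$ along the smooth Cartier divisor $E_S$. Since $S$ is smooth over $k$, the divisor $E_S$ over $V$ has the same numbers $N,i,j$. Now (3.1) gives $1+i-N\ge\varepsilon j$. If the centre of $E$ lies in $Z$, then $j>0$. ∎

## 4. The torus fibration attached to a vertex

### Frames

Fix $v\le\sigma$ and $y\in X_v\cap V_\sigma$. The functions $\ell$ in Proposition 3.1(a) are the interior lattice points of a full-dimensional cone in $\{\ell:\ell(v)=0\}$. They therefore include a basis $\ell_1,\dots,\ell_d$ of this lattice.

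Choose lifts $g_{\ell_i}$ as in Proposition 3.1(a), and send the constant function $1$ to $t$. This defines a homomorphism $\Lambda_\sigma\to K(X)^\times$, written $\ell\mapsto g_\ell=g^v_\ell$. We call it a *$v$-frame* at $y$.

By (F2) and (F3), any lift as in Proposition 3.1(a) generates $\mathcal O(-D_\ell)$ at the points of $X_v\setminus Z$ near $y$. Hence, near $y$,
$$g_\ell\text{ is a local equation of }D_\ell\text{ along }X_v\setminus Z,\qquad g_\ell|_{X_v}=z^{m(\ell)}\ \text{ if }\ell(v)=0.\tag{4.1}$$

### Formal neighbourhoods

For a cell $\tau$ put $X_\tau^*=X_\tau\setminus\overline{Z\cap O_\tau}$. Thus $X_v^*=X_v$ and $X_e^*=X_e\setminus Z_e$. Since $Z$ contains no orbit, $Z\cap X_\tau^*$ has codimension at least $2$ in $X_\tau^*$.

Let $\widehat{\mathcal O}_\tau$ be the structure sheaf of the completion of $\mathcal X$ along $X_\tau$. Define $\mathfrak X_\tau$ to be the space $X_\tau^*$ with the sheaf of topological rings
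$$U\longmapsto\widehat{\mathcal O}_\tau(U\setminus Z).$$
Restriction of functions gives a morphism from $\mathfrak X_\tau$ to the $t$-adic completion of $\mathcal X$.

**Lemma 4.1.** *Let $v\le\tau\le\sigma$ and $y\in X_\tau^*\cap V_\sigma$. Near $y$, a $v$-frame identifies $\mathfrak X_\tau$ with the completion of $\mathcal Y_\sigma$ along $Y_\tau$, by $\chi^\ell\mapsto g_\ell$. In particular $\mathfrak X_\tau$ is a formal scheme, and it is the completion of $\mathfrak X_v$ along $X_\tau^*$.*

*Proof.* The frame defines a rational map $\pi:\mathcal X\dashrightarrow\mathcal Y_\sigma$. Near $y$, it is regular along $X_v\setminus Z$ and restricts there to the identification in (F3). By (F2) it pulls the ideal of $Y_\tau$ back to that of $X_\tau$.

So at closed points of $X_\tau\setminus Z$ the map $\pi$ induces surjections of completed local rings. These rings are domains of dimension $d+1$, so the surjections are isomorphisms and $\pi$ is étale there. It therefore identifies the completions along $X_\tau\setminus Z$ and $Y_\tau\setminus Z$.

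It remains to show that functions on the completion of $\mathcal Y_\sigma$ extend uniquely across $Z\cap X_\tau^*$. Let $\mathcal J_n$ be the ideal generated by the $\chi^\ell$ with $\sum_{w\le\tau}\ell(w)\ge n$. These ideals are cofinal with the powers of the ideal of $Y_\tau$. By induction on $n$ and passage to the limit, it suffices to prove the extension property for $\mathcal G=\mathcal J_n/\mathcal J_{n+1}$.

This is a torsion-free equivariant coherent sheaf on $Y_\tau$. A section defined away from $Z$ extends uniquely to $\mathcal G^{\vee\vee}$, because $Z$ has codimension at least $2$. The quotient $\mathcal G^{\vee\vee}/\mathcal G$ is equivariant, so its associated points are generic points of orbits. It therefore has no nonzero section supported in $Z$. Hence the extension lies in $\mathcal G$. ∎

Note that a rational function which is regular, or invertible, at the points of $X_v\setminus Z$ near $y$ defines a function, or a unit, on $\mathfrak X_v$ near $y$.

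Let $T_v$ be the generic fibre of $\mathfrak X_v$ in the sense of [Ber96, §1]. It has a morphism to $X^{\rm an}$ compatible with centres. If $x\in T_v$ has centre in $O_\tau$ and $\tau\le\sigma$, define $p_v(x)\in\operatorname{int}\tau$ by
$$\ell(p_v(x))=\operatorname{val}_x g^v_\ell\qquad(\ell\in P_\sigma).$$
By (4.1), $g_\ell^v$ is determined by $\ell|_\tau$ up to a unit of $\mathfrak X_v$ near the centre. So $p_v(x)$ depends neither on the frame nor on $\sigma$.

**Proposition 4.2.** *The map $p_v:T_v\to\operatorname{St}(v)$ is an affinoid torus fibration with affine chart $\psi_v$. The morphism $T_v\to X^{\rm an}$ is an open immersion.*

*Proof.* Fix a basis of $M_v$ and use $\psi_v$ to regard $\operatorname{St}(v)$ as an open subset of $\mathbb R^d$.

*Step 1: one maximal cell.* Let $\mathcal J$ be the ideal of $X_v$ in $\mathfrak X_v$. Two frames differ by sections of $1+\mathcal J$. The formal scheme $\mathfrak X_v|_{X_v\cap V_\sigma}$ is affine, so $H^1(1+\mathcal J)$ vanishes on it. We can therefore multiply the local frames by sections of $1+\mathcal J$, keeping $t$ fixed, so that they agree on overlaps.

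Such a multiplication acts as the identity on each $\mathcal J_n/\mathcal J_{n+1}$, so the modified frames still give isomorphisms. Thus $\mathfrak X_v|_{X_v\cap V_\sigma}$ is isomorphic to the completion of $\mathcal Y_\sigma$ along $Y_v$. On generic fibres we get an isomorphism over $\sigma\cap\operatorname{St}(v)$,
$$\zeta_\sigma=(\zeta_{\sigma,1},\dots,\zeta_{\sigma,d}):p_v^{-1}(\sigma)\xrightarrow{\ \sim\ }\operatorname{trop}^{-1}\big(\sigma\cap\operatorname{St}(v)\big).$$
The sets $p_v^{-1}(\sigma)$ form a finite cover by closed analytic domains, so $p_v$ is continuous. By (4.1), $\zeta_{\sigma,i}/\zeta_{\sigma',i}$ is a section of $1+\mathcal J$ on the overlap. Hence $|\zeta_{\sigma,i}/\zeta_{\sigma',i}-1|<1$ there.

*Step 2: gluing over convex sets.* Let $\Pi\subset\operatorname{St}(v)$ be a rational convex polytope. The space $\operatorname{trop}^{-1}(\Pi)$ is affinoid. Its functions are the convergent Laurent series $\sum a_mz^m$, with supremum norm $\max_m|a_m|\,\|z^m\|_\Pi$, where $\|z^m\|_\Pi=\exp(-\min_\Pi m)$ [Gub, §4].

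Call an isomorphism $\zeta:p_v^{-1}(\Pi)\to\operatorname{trop}^{-1}(\Pi)$ *admissible* if $|\zeta_i/\zeta_{\sigma,i}-1|<1$ wherever both are defined. It then commutes with the maps to $\Pi$. Multiplying the $\zeta_i$ by functions $1+h_i$ with $\|h_i\|<1$ preserves admissibility, because the substitution $z_i\mapsto z_i(1+h_i)$ differs from the identity by an operator of norm less than $1$.

We show that every $d$-dimensional $\Pi$ has an admissible isomorphism. Consider the hyperplanes spanned by the codimension one cones of the fan of $X_v$, and induct on the number of them that meet the interior of $\Pi$. If there are none, use $\zeta_\sigma$.

Otherwise one of them cuts $\Pi$ into $\Pi_+$ and $\Pi_-$, with intersection $\Pi_0$. Choose admissible $\zeta^\pm$ over $\Pi_\pm$. Over $\Pi_0$ write
$$\zeta_i^+/\zeta_i^-=1+h_i(\zeta^+),\qquad \epsilon:=\max_i\|h_i\|_{\Pi_0}<1.$$
If a linear function attains its minimum over $\Pi$ in one half, then by convexity its minimum over the other half is attained on $\Pi_0$. So each monomial has the same norm on $\Pi_0$ as on one of $\Pi_\pm$. Sorting monomials gives $h_i=h_i^++h_i^-$, where $h_i^\pm$ converges over $\Pi_\pm$ and has norm at most $\epsilon$ there.

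Replace $\zeta_i^+$ by $\zeta_i^+/(1+h_i^+(\zeta^+))$ and $\zeta_i^-$ by $\zeta_i^-(1+h_i^-(\zeta^-))$. Since $\|h_i^-(\zeta^+)-h_i^-(\zeta^-)\|_{\Pi_0}\le\epsilon^2$, the new error is at most $\epsilon^2$. Iteration converges to admissible isomorphisms that agree over $\Pi_0$, and these glue. This proves the first assertion.

*Step 3: open immersion.* Let $\operatorname{Spec}A\subset\mathcal X$ be an affine open set on which the functions $g_{\ell_i}$ of a frame are regular and (4.1) holds. Let $T'\subset T_v$ be the domain of points with centre in $\operatorname{Spec}A$. The frame identifies $T'$ with an analytic domain in the torus. Under this identification, $T'\to X^{\rm an}$ is a section over $T'$ of the separated morphism
$$\pi=(g_{\ell_1},\dots,g_{\ell_d}):\big(\operatorname{Spec}A[1/(tg_{\ell_1}\cdots g_{\ell_d})]\big)^{\rm an}\to(\mathbb G_m^d)^{\rm an}.$$
So it is a closed immersion into $\pi^{-1}(T')$. Both spaces are normal of pure dimension $d$, so it is an isomorphism onto a union of connected components. Thus $T'$ embeds as an analytic domain of $X^{\rm an}$. Two points of $T_v$ with the same image have the same centre, so $T_v\to X^{\rm an}$ is injective.

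It follows that each compact domain $p_v^{-1}(\Pi)$ embeds as an analytic domain of $X^{\rm an}$. By Step 2, its points over the interior of $\Pi$ are inner over $K$. Such points lie in the topological interior of the domain in $X^{\rm an}$ [Ber93, Proposition 1.5.5]. So the morphism is an open immersion. ∎

From now on we regard $T_v$ as an open subset of $X^{\rm an}$. Away from $Z$, the space $\mathfrak X_v$ is the ordinary completion, and frames differ by units. Hence:
$$\text{if }c(x)\in O_\tau\setminus Z,\text{ then }x\in T_v\text{ for all }v\le\tau,\text{ and the points }p_v(x)\text{ coincide.}\tag{4.2}$$

## 5. Comparing the vertex charts

In general $p_v\neq p_w$ on $T_v\cap T_w$. We show that they agree on the smaller sets
$$F_v=p_v^{-1}(\overline W_v),$$
which are compact by Proposition 4.2.

**Lemma 5.1.** *Let $v,w$ be vertices of a cell $\tau$, and let $p\in\overline W_v\cap\tau$ and $q\in\overline W_w\cap\tau$. If $p-q\in\mathbb R_{\ge0}(\tau-v)$ and $q-p\in\mathbb R_{\ge0}(\tau-w)$, then $p=q$.*

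*Proof.* Induct on $\dim\tau$, the case of a point being trivial. Take $a_\tau$ as origin. For each facet $\phi$ let $\gamma_\phi$ be the linear function equal to $1$ on $\phi$, and put $\gamma=\max_\phi\gamma_\phi$.

Write $p=\gamma(p)p'$ with $p'\in\overline W_v\cap\partial\tau$, and similarly $q=\gamma(q)q'$. Let $\phi$ be a facet containing $p'$. It contains $v$, since $\overline W_v\subset\operatorname{St}(v)$. So $\gamma_\phi$ attains its maximum over $\tau$ at $v$, and $\gamma_\phi(p-q)\le0$. Therefore
$$\gamma(p)=\gamma_\phi(p)\le\gamma_\phi(q)\le\gamma(q).$$
By symmetry equality holds throughout.

If $\gamma(p)=0$, we are done. Otherwise $q'\in\phi$, and hence $w\in\phi$. The vector $p'-q'$ is a positive multiple of $p-q$ and is parallel to $\phi$. So $p',q'$ satisfy the hypotheses in $\phi$, and $p'=q'$ by induction. ∎

**Proposition 5.2.** *We have $p_v=p_w$ on $F_v\cap F_w$.*

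*Proof.* Let $x\in F_v\cap F_w$ have centre $y\in V_\sigma$. Then $v,w\le\sigma$. Take $\ell$ and $g$ as in Proposition 3.1(a) for $v$. Near $y$, the quotient $g/g^v_\ell$ is a unit on $\mathfrak X_v$. Since $g\in\mathcal O(-D_\ell)$, the quotient $g/g_\ell^w$ is a function on $\mathfrak X_w$. Hence
$$\ell(p_v(x))=\operatorname{val}_xg\ge\ell(p_w(x)).$$
These $\ell$ generate a dense subcone of the dual of $\mathbb R_{\ge0}(\sigma-v)$. So $p_v(x)-p_w(x)\in\mathbb R_{\ge0}(\sigma-v)$. The same holds with $v$ and $w$ exchanged, and Lemma 5.1 applies. ∎

To reach the minimal discriminant we also need to know where adjacent charts agree completely.

**Lemma 5.3.** *Let $e=[v,w]$ be an edge and suppose $c(x)\in X_e\setminus Z_e$. Then $x\in T_v$ if and only if $x\in T_w$, and in that case $p_v(x)=p_w(x)$.*

*Proof.* The generic fibre of a completion along a subscheme consists of the points with centre in that subscheme [Ber96, Proposition 1.3]. So by Lemma 4.1, both conditions say that $x$ comes from the generic fibre of $\mathfrak X_e$. By (4.1), $g_\ell^v/g_\ell^w$ is a unit on $\mathfrak X_e$. ∎

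The next lemma is a version of Gross and Siebert's description of the log singular locus [GS06, §§3–4]. We prove the form we need.

**Lemma 5.4.**

(a) *We have $Z=\bigcup_eZ_e$.*

(b) *If $e\le\tau$ and $Z_e\cap X_\tau\ne\emptyset$, then $(e,\kappa)$ is singular for some $(d-1)$-cell $\kappa\ge\tau$.*

*Proof.* Let $e=[v,w]\le\sigma$. For $\ell\in\Lambda_\sigma$ consider the rational function
$$u_\ell=(g_\ell^v/g_\ell^w)|_{X_e}.$$
It is determined by the conditions (4.1) at the generic point of $X_e$, so it does not depend on the frames. It is invertible on $(X_e\cap V_\sigma)\setminus Z$.

If $\ell$ is constant on $e$, then $u_\ell$ is a ratio of restrictions of characters. It is then invertible on the torus $O_e$ and at the fixed point $O_\sigma$, so it is constant. Let $\partial\ell$ be the integral slope of $\ell$ from $v$ to $w$. We conclude that there is a rational function $f_{e,\sigma}$, unique up to a constant, such that
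$$u_\ell=\text{const}\cdot f_{e,\sigma}^{\,\partial\ell}.\tag{5.1}$$

A basis element $\ell_i$ of a $v$-frame has $\partial\ell_i>0$, and $g^v_{\ell_i}/g^w_{\ell_i}$ is a function on $\mathfrak X_w$. Since $X_e$ is normal, $f_{e,\sigma}$ is regular on $X_e\cap V_\sigma$. Its zero set is a divisor contained in $Z$. It therefore has no boundary component, and it lies in $Z_e$.

*Claim. If $y\in O_\tau$ is a closed point, $\tau\le\sigma$, and $f_{e,\sigma}(y)\ne0$ for all edges $e\le\tau$, then $y\notin Z$.*

Fix $v\le\tau$ and a $v$-frame at $y$. For each vertex $w\le\tau$, the quotient $g^v_{\ell_i}/g^w_{\ell_i}$ is a function on $\mathfrak X_w$ near $y$. Using (5.1) along a path of edges from $v$ to $w$, we see that it does not vanish at $y$. So near $y$, the effective Weil divisor $\operatorname{div}g^v_{\ell_i}-D_{\ell_i}$ meets $X_0$ only in $Z$. A component of it through $y$ would meet the Cartier divisor $X_0$ in dimension at least $d-1$, whereas $\dim Z\le d-2$. So this divisor is zero near $y$.

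Thus $\operatorname{div}g^v_\ell=D_\ell$ near $y$ for all $\ell$, and the frame defines a morphism $\pi$ to $\mathcal Y_\sigma$ there. Together with $\mathfrak X_v\to\mathcal X$, it gives homomorphisms
$$\widehat{\mathcal O}_{\mathcal Y_\sigma,y}\to\widehat{\mathcal O}_{\mathcal X,y}\to\widehat{\mathcal O}_{\mathcal Y_\sigma,y}$$
whose composite is the identity. The second is a surjection of domains of equal dimension, so both are isomorphisms. Hence $\pi$ is étale at $y$, which proves the claim.

The claim for $\tau=e$ shows that
$$\{f_{e,\sigma}=0\}=Z_e\cap V_\sigma.\tag{5.2}$$
The claim for general $\tau$ then gives (a).

For (b), choose $m\in M_v$ with slope $1$ along $e$, and let $n$ be the lattice length of $e$. For $\sigma\ge\tau$ put $\ell_\sigma=m\circ\psi_v|_\sigma$, and normalize $f_{e,\sigma}=u_{\ell_\sigma}$. Let $m_\sigma\in M_w$ be the parallel transport of $m$ through $\sigma$.

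At the generic point of $X_e$, the function $g^v_{\ell_\sigma}$ is an equation of $nX_w$ and restricts to $z^m$ on $X_v$. Likewise $t^{-n}g^w_{\ell_\sigma}$ is an equation of $-nX_v$ and restricts to $z^{m_\sigma}$ on $X_w$. So $f_{e,\sigma}$ depends on $\sigma$ only through $m_\sigma$.

Suppose that no pair $(e,\kappa)$ with $\kappa\ge\tau$ is singular. The maximal cells containing $\tau$ are connected through such $\kappa$, so all $m_\sigma$ agree. The $f_{e,\sigma}$ then define a regular function on the complete variety $X_\tau$. It is constant, and it is nonzero at the fixed points. By (5.2), $Z_e\cap X_\tau=\emptyset$. ∎

## 6. Proof of Theorem A

By Proposition 5.2, the maps $p_v$ glue to a continuous map
$$\rho_F:F=\bigcup_vF_v\to B$$
on a compact subset of $X^{\rm an}$. Put $G=X^{\rm an}\setminus F$.

### The fibration

Let $b\in B$ have flag $\tau_0<\dots<\tau_l$, and let $U_b$ be the open star of its simplex in the triangulation. Every point of $U_b$ lies in the interior of a cell containing $\tau_l$. It also lies in some $\overline W_w$, and every such $w$ is a vertex of $\tau_0$. Applying Lemma 5.3 along the edges of $\tau_0$ gives the following statement.

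**(∗)** *Let $v\le\tau_0$ and $x\in p_v^{-1}(U_b)$. Suppose that $c(x)\notin Z_e$ for all edges $e\le\tau_0$. Then $x\in T_w$ and $p_w(x)=p_v(x)$ for all $w\le\tau_0$. In particular $x\in F$ and $\rho_F(x)=p_v(x)$.*

Suppose $b\notin\Gamma_{\min}$. By Lemma 5.4(b), $Z_e\cap X_{\tau_l}=\emptyset$ for all $e\le\tau_0$, so the hypothesis of (∗) always holds. Applying (∗) to each vertex of $\tau_0$, we get, for any $v\le\tau_0$,
$$\rho_F^{-1}(U_b)=p_v^{-1}(U_b),\qquad\rho_F=p_v\text{ on this set}.\tag{6.1}$$
By Proposition 4.2, $\rho_F^{-1}(B\setminus\Gamma_{\min})$ is open in $X^{\rm an}$, and $\rho_F$ is an affinoid torus fibration on it with charts $\psi_v$. These are the Gross–Siebert charts on the $W_v$, and they are integral affine charts on the interiors of maximal cells.

### The extension

To prove part 2 it remains to extend $\rho_F$ continuously so that $G$ maps into $\Gamma_{\min}$.

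The *type* of $x\in G$ is the pair $\theta(x)=(\tau,I)$, where $c(x)\in O_\tau$ and $I=\{e:c(x)\in Z_e\}$. By (4.2) we have $c(x)\in Z$. So by Lemma 5.4(a), $I$ is a nonempty set of edges of $\tau$. Order the finitely many types that occur by inclusion in both entries.

For a type $\theta=(\tau,I)$, let $\Gamma_\theta$ be the union of the simplices whose flags satisfy $\tau_l\le\tau$ and $e\le\tau_0$ for some $e\in I$. It increases with $\theta$, and it lies in $\Gamma_{\min}$ by Lemma 5.4(b). It is a cone with apex $a_\tau$, so it is a compact contractible polyhedron and hence a retract of a cube. By Tietze's theorem, any continuous map to $\Gamma_\theta$ from a closed subset of a compact Hausdorff space extends to the whole space.

Put $G_\theta=\{x\in G:\theta(x)\le\theta\}$. This set is defined by a Zariski open condition on $c(x)$, so it is closed in $G$. Let $\overline G_\theta$ be its closure in $X^{\rm an}$. We claim that
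$$\rho_F(F\cap\overline G_\theta)\subset\Gamma_\theta.\tag{6.2}$$
Let $x_0\in F_v\cap\overline G_\theta$, and let $b=p_v(x_0)$ have flag $\tau_0<\dots<\tau_l$. The open neighbourhood $p_v^{-1}(U_b)$ of $x_0$ contains some $x\in G_\theta$. Since $x\notin F$, (∗) gives an edge $e\le\tau_0$ with $c(x)\in Z_e$, and so $e\in I$. Also $c(x)\in X_{\tau_l}$, and so $\tau_l\le\tau$. Thus $b\in\Gamma_\theta$.

Enumerate the types so that smaller ones come first. We extend $\rho_F$ successively over the sets $\overline G_\theta$, maintaining the condition that $\rho(x)\in\Gamma_{\theta(x)}$ for $x\in G$.

At the step for $\theta$, the map is already defined on a closed subset of $\overline G_\theta$. It sends that subset into $\Gamma_\theta$, by (6.2) and the maintained condition. Extend it to a map $\overline G_\theta\to\Gamma_\theta$. Every newly added point has type exactly $\theta$, so the condition persists.

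After finitely many steps we obtain a continuous $\rho:X^{\rm an}\to B$ with $\rho(G)\subset\Gamma_{\min}$. This proves part 2.

### The skeleton

For $b\in\operatorname{int}\tau$ and $v\le\tau$, let $\iota(b)$ be the Gauss point of the affinoid torus $p_v^{-1}(b)$. In the toric model, one sees that its centre is the generic point $\eta$ of $O_\tau$. Among the points of $p_v^{-1}(b)$ with centre $\eta$, it is the unique one minimizing the valuation of every element of $\mathcal O_{\mathcal X,\eta}$.

Since $\eta\notin Z$, this description is independent of $v$ by (4.2). The map $\iota$ is continuous on each $\operatorname{St}(v)$. Choosing $v$ with $b\in\overline W_v$ gives $\rho(\iota(b))=b$. So $\iota$ is an embedding.

Suppose that $\Omega$ generates $\omega_X^{\otimes n}$. After multiplying $\Omega$ by a power of $t$, its divisor on $\mathcal X$ is effective, is supported on $X_0$, and omits some component. By adjunction,
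$$\omega_{\mathcal X/R}|_{X_v}\cong\mathcal O(K_{X_v}+\partial X_v)\cong\mathcal O_{X_v}.$$
So this divisor cannot meet a component that it omits. Since $X_0$ is connected, the divisor is zero.

Consequently, up to an additive constant, the weight of $\Omega$ at a divisor $E$ of multiplicity $N$ is $n\,a(E)/N$. By Proposition 3.1(b), the minimum is attained exactly when $a(E)=0$, and all such $E$ have centre in the toroidal locus. There, the divisors of log discrepancy zero are precisely the toroidal divisors. These are the points $\iota(b)$ with $b$ rational. Taking closures gives $\operatorname{Sk}(X)=\iota(B)$.

Finally, choose a regular subdivision of the cone complex over $B$. It defines an snc modification of the toroidal locus of $\mathcal X$. By compactification and resolution, this extends to a proper snc model of a resolution of $X$, or of $X$ itself if $X$ is smooth. The map $\iota$ identifies the simplices of the subdivision, with their integral affine structures, with faces of the skeleton of that model. These faces define the piecewise integral affine structure of $\operatorname{Sk}(X)$ [MN]. This proves part 1. ∎

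## 7. Proof of Theorem B

We recall the description of the degeneration from [Gro, Theorem 3.10, Proposition 3.14 and their proofs]; see also [Y24, §3]. Let $N$ be a lattice of rank $d+r$ with dual $M$. The family $\mathcal X$ lies in the base change to $R$ of a toric variety with character lattice $\widetilde M=M\oplus\mathbb Z$, where $t=z^{(0,1)}$. The generic fibre has trivial canonical class.

Each cell is a Minkowski sum of lattice polytopes,
$$\tau=\tau^0+\tau^1+\dots+\tau^r\subset N_{\mathbb R}.$$
In the notation of [Y24], $\tau^0=\nu_\tau$ and $\tau^i=\beta_i^*(\mu_\tau)$. The stratum $O_\tau$ is the ambient orbit of the cone $C_\tau$ generated by $\tau^0\times\{1\}$ and the $\tau^i\times\{0\}$ for $i\ge1$.

For a maximal cell $\sigma$, there are $m_1,\dots,m_r\in\widetilde M$ such that $m_i$ equals $1$ on $\sigma^i\times\{0\}$ and $0$ on the other generators of $C_\sigma$. In the affine chart of $C_\sigma$, the equations of $\mathcal X$ are
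$$z^{m_i}=tf_i\qquad(1\le i\le r),$$
where $f_i$ is regular and $f_i(O_\sigma)\ne0$. For $m\in\widetilde M$, the monomial $z^m$ is a local equation at $O_\sigma$ of $D_\ell$, where $\ell=\langle m,(\cdot,1)\rangle|_\sigma$.

The tropical contraction $\delta:\operatorname{trop}(X)\to B$ is constructed in [Y21, Theorem 1.2 and §5.3] and recalled in [Y24, §4]. We use only the description of its fibres. If $b$ has flag $\tau_0<\dots<\tau_l$, then
$$\delta^{-1}(b)=\operatorname{trop}(X)\cap\Big(b+\sum_{i=1}^r\operatorname{cone}_{\mathbb T}(\tau_0^i)\Big).\tag{7.1}$$
Here $\operatorname{cone}_{\mathbb T}$ denotes combinations with coefficients in $[0,\infty]$, taken in the tropical toric variety.

*Step 1: the frames are monomials.* Let $v=v^0+\dots+v^r$ be a vertex of $\sigma$, and put $s_i=z^{m_i}/t$. The exponent of $s_i$ vanishes on $\sigma\times\{1\}$, equals $1$ on $(v^i,0)$, and vanishes on $(v^j,0)$ for the other $j\ge1$. So for $m$ and $\ell$ as above,
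$$z^m=g^v_\ell\prod_{i=1}^r s_i^{\langle m,(v^i,0)\rangle},\tag{7.2}$$
where $g_\ell^v$ is the unique monomial whose exponent restricts to $\ell$ and kills $(v^1,0),\dots,(v^r,0)$.

Suppose $\ell\ge0$ and $\ell(v)=0$. The exponent of $g_\ell^v$ then vanishes on $C_v$, and on each summand $\sigma^i$ it is minimized at $v^i$. So it is nonnegative on $C_\sigma$. Thus $g_\ell^v$ is regular on the chart, lies in $\mathcal O(-D_\ell)$, and restricts to the required character of $X_v$. These monomials therefore form a $v$-frame.

Since $s_i=f_i$ on $X$, equation (7.2) gives
$$\operatorname{trop}(x)=p_v(x)+\sum_{i=1}^r\operatorname{val}_x(f_i)\,v^i\qquad(x\in p_v^{-1}(\sigma)).\tag{7.3}$$
The $f_i$ are nonzero at the generic points of the orbits in $V_\sigma$, so $\operatorname{trop}(\iota(b))=b$. Together with Theorem A(1), this proves the first assertion.

*Step 2: the fibres of $p_v$.* We claim that for $b\in\operatorname{St}(v)$,
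$$p_v^{-1}(b)=X^{\rm an}\cap\operatorname{trop}^{-1}\Big(b+\sum_{i=1}^r[0,\infty]\,v^i\Big).\tag{7.4}$$
The inclusion $\subset$ is (7.3).

For the converse, choose $\sigma\ni b$. The right side lies in the ambient chart $\operatorname{Spec}K[C_v^\perp\cap\widetilde M][s_1,\dots,s_r]$ and satisfies $|s_i|\le1$. Project it to the torus $\operatorname{Spec}K[C_v^\perp\cap\widetilde M]$. Its image lies in the affinoid torus over $\psi_v(b)$, and by Lemma 4.1 the subset $p_v^{-1}(b)$ already maps onto that affinoid torus. So it suffices to show that the projection is injective.

Each $f_i$ is an $R$-linear combination of monomials $z^m$ with $m\in C_\sigma^\vee$. If such a monomial involves some $s_j$ in (7.2), then $\ell\ge0$ and $\ell(v)>0$, and so $\ell(b)>0$. Over a fixed point of the affinoid torus, $f_i$ is therefore a polynomial in $s$ whose nonconstant coefficients have absolute value less than $1$.

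Thus $s\mapsto f(s)$ is a strict contraction of the closed unit polydisc over every complete extension field. The equation $s=f(s)$ has at most one solution there. This proves (7.4).

*Step 3: the fibres of $\delta\circ\operatorname{trop}$.* Let $b\notin\Gamma_{\min}$ have flag $\tau_0<\dots<\tau_l$, and choose $v\le\tau_0$ and $\sigma\ge\tau_l$. By (6.1), (7.1) and (7.4),
$$\rho^{-1}(b)=p_v^{-1}(b)\subset(\delta\circ\operatorname{trop})^{-1}(b).$$

Conversely, suppose $\operatorname{trop}(x)=b+\sum_i n_i$ with $n_i\in\operatorname{cone}_{\mathbb T}(\tau_0^i)$. Then $\operatorname{val}_xz^m\ge\langle m,(b,1)\rangle$ for all $m\in C_\sigma^\vee\cap\widetilde M$, so the centre $y=c(x)$ lies in $X_{\tau_l}\cap V_\sigma$. Moreover $\operatorname{val}_xf_i=\langle m_i,(n_i,0)\rangle$, so $n_i\ne0$ implies $f_i(y)=0$.

Suppose that $n_i\neq0$ and that $\tau_0^i$ is not a point. Then $\tau_0$ has an edge $e=[w_1,w_2]$ with $w_1^i\ne w_2^i$. Each vector $w_2^j-w_1^j$ is a nonnegative multiple of $w_2-w_1$, because it comes from a Minkowski summand of $e$. For $m$ with slope $1$ along $e$, equations (5.1) and (7.2) give
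$$f_{e,\sigma}=\text{const}\cdot\prod_{j=1}^rf_j^{\langle m,(w_2^j-w_1^j,0)\rangle}\Big|_{X_e}.$$
All exponents are nonnegative, and the $i$-th is positive. By (5.2), $y\in Z_e\cap X_{\tau_l}$. Lemma 5.4(b) then gives $b\in\Gamma_{\min}$, a contradiction.

So $n_i\in[0,\infty]v^i$ for every $i$, and $x\in p_v^{-1}(b)$ by (7.4). Thus $\delta\circ\operatorname{trop}$ and $\rho$ have the same fibres over $B\setminus\Gamma_{\min}$. Theorem A(2) completes the proof. ∎

## References

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[Ber93] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[Ber96] V. Berkovich, *Vanishing cycles for formal schemes II*, Invent. Math. 125 (1996).

[Gro] M. Gross, *Toric degenerations and Batyrev–Borisov duality*, Math. Ann. 333 (2005).

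[GS06] M. Gross, B. Siebert, *Mirror symmetry via logarithmic degeneration data I*, J. Differential Geom. 72 (2006).

[GS11] M. Gross, B. Siebert, *From real affine geometry to complex geometry*, Ann. of Math. 174 (2011).

[Gub] W. Gubler, *Tropical varieties for non-archimedean analytic spaces*, Invent. Math. 169 (2007).

[Kaw] M. Kawakita, *Inversion of adjunction on log canonicity*, Invent. Math. 167 (2007).

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987).

[KS] M. Kontsevich, Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, in The Unity of Mathematics, Progr. Math. 244 (2006).

[MN] M. Mustaţă, J. Nicaise, *Weight functions on non-Archimedean analytic spaces and the Kontsevich–Soibelman skeleton*, Algebr. Geom. 2 (2015).

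[MPS] E. Mazzon, L. Pille-Schneider, *Toric geometry and integral affine structures in non-archimedean mirror symmetry*, arXiv:2110.04223.

[NXY] J. Nicaise, C. Xu, T. Y. Yu, *The non-archimedean SYZ fibration*, Compos. Math. 155 (2019).

[PS] L. Pille-Schneider, *Hybrid toric varieties and the non-archimedean SYZ fibration on Calabi–Yau hypersurfaces*, arXiv:2210.05578.

[St] The Stacks Project Authors, *The Stacks Project*.

[Y21] Y. Yamamoto, *Tropical contractions to integral affine manifolds with singularities*, arXiv:2105.10141.

[Y24] Y. Yamamoto, *Non-archimedean SYZ fibrations via tropical contractions*, arXiv:2404.04972.
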